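# EF1 Is in NC

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic algorithm with polylogarithmic depth and polynomial work that computes an allocation that is envy-free up to one good (EF1), for any number of agents with arbitrary additive valuations. This settles the main open question of Gowda, Hershkowitz, Huang and Kehne, who asked whether sublinear depth is possible. The algorithm reduces EF1 to five weighted bipartite matching problems. With two more, the allocation also achieves at least 0.3 times the maximum Nash welfare. For subadditive valuations, we show that logarithmically many matchings give a complete ½-EFX allocation.

## 1. Introduction

There are $n$ agents and a set $M$ of $m$ indivisible goods. Agent $i$ has value $v_{ig}\ge 0$ for good $g$ and value $v_i(S)=\sum_{g\in S}v_{ig}$ for a bundle $S$. An *allocation* is a partition $(A_1,\dots,A_n)$ of all the goods. It is *EF1* [8, 16] if, for all $i,j$ with $A_j\neq\emptyset$, some $g\in A_j$ satisfies
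$$v_i(A_i)\ge v_i(A_j\setminus\{g\}).$$

Round Robin and envy-cycle elimination find EF1 allocations in polynomial time, but they hand out one good at a time. Garg and Psomas [13] initiated the study of parallel algorithms for the problem. They showed that reproducing Round Robin with a given agent order is CC-hard, which is evidence that it cannot be parallelized. This left open whether finding *some* EF1 allocation is inherently sequential.

### Previous results

| Instances | Guarantee | Complexity | Source |
|---|---|---|---|
| $n\le3$, or identical valuations | EF1 | NC | [13] |
| $v_{ig}\in\{0,w_g\}$, with $O(1)$ distinct $w_g$ | EF1, Pareto optimal | RNC | [13] |
| $n=O(1)$, or certain sparse instances | EF1 | NC | [14] |
| all | EF1 | randomized depth $\tilde O(m/n)$ | [14] |
| all | envy-free up to $\tilde O(\sqrt{m/n})$ goods | RNC | [14] |

Gowda, Hershkowitz, Huang and Kehne [14] asked whether all additive instances admit an EF1 algorithm with sublinear depth and polynomial work. They also asked whether the case $n=\operatorname{polylog}(m)$ is in NC.

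More recently, Lin, Liu, Tao and Zhou [15] found EF1 allocations with $O(n^8\log m)$ comparison queries. Dupré la Tour and Igarashi [10] did so in polynomial time with $O(n^5\log^2m)$ value queries. Simulating these algorithms query by query takes a number of rounds polynomial in $n$. To our knowledge, no algorithm with polylogarithmic depth and polynomial work was known for general instances, even with randomization.

### New results

**Theorem 1.** *For any number of agents with additive valuations, an EF1 allocation can be computed in NC.*

The algorithm solves five bipartite matching problems with polynomially bounded weights, and everything else it does is in $\mathrm{NC}^2$. Using only the classical matching algorithm of Mulmuley, Vazirani and Vazirani [17], it runs in $\mathrm{RNC}^2$. The deterministic bound uses the recent matching algorithm of Chatterjee, Ghosh, Gurjar, Raj and Thierauf [5].

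The allocation can also be made approximately efficient. The *Nash welfare* of $A$ is $(\prod_i v_i(A_i))^{1/n}$. Let OPT be its maximum over all allocations.

**Theorem 2.** *For additive valuations, an EF1 allocation with Nash welfare at least $0.3\cdot\mathrm{OPT}$ can be computed in NC.*

Better constants are known sequentially, for example in [3]. We know of no earlier constant-factor approximation in NC, even without a fairness requirement. The task in Theorem 2 contains bipartite perfect matching as the case $m=n$ with values in $\{0,1\}$.

Our last result goes beyond additivity. An allocation is *½-EFX* if $v_i(A_i)\ge\frac12v_i(A_j\setminus\{g\})$ for all $i,j$ and all $g\in A_j$. Plaut and Roughgarden [18] proved that such allocations exist for monotone subadditive valuations.

**Theorem 3.** *For monotone subadditive valuations, a ½-EFX allocation can be computed in NC using $O(\log m)$ rounds of value queries.*

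### The main idea

One matching reserves a good for each agent that she likes at least as much as every unreserved good. After scaling, it remains to allocate goods with values $u_{ig}\in[0,1]$ so that no agent envies another by more than 1.

Consider an equilibrium of the Fisher market in which all agents have the same budget. Let $\beta_i$ be the price agent $i$ pays per unit of value. The equilibrium can be rounded down, leaving at most $n$ goods unallocated, so that agent $i$'s unspent money $d_i$ lies in $[0,\beta_i]$. If $i$ now envies $j$, her envy is at most
$$\frac{d_i-d_j}{\beta_i}\le 1-\frac{d_j}{d_i}.$$

We allocate the leftover goods by a maximum-weight matching with weights $d_iu_{ig}$. That is, *each agent's values are weighted by her unspent money*. Swapping two goods cannot improve this matching, so it adds at most $d_j/d_i$ to the envy of $i$ for $j$. The two bounds sum to exactly 1.

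This calculation has no slack, and we compute the equilibrium and the matching only to inverse-polynomial accuracy. To obtain exact EF1, we round with a small margin, eliminate envy cycles, and perturb the $d_i$ according to the resulting acyclic envy graph.

**Credits.** Reserving one good per agent is a standard device [1, 11], and rank-weighted matchings are used in [14]. Our market discretizes Shmyrev's convex program [20], whose flow structure was exploited by Végh [21]. The rounding uses the slots of Shmoys and Tardos [19]. Barman and Krishnamurthy [2] round equilibria to a weaker guarantee than EF1, in which one good is added to the envious agent's bundle and another is removed from the envied bundle. Brustle et al. [4] bound envy through maximum-weight matchings. The main new ingredient is the completion step, Lemma 9.

## 2. Preliminaries

Values are rationals in binary, and $L$ is the input length. "Polynomial" means polynomial in $L$. NC means logspace-uniform circuits of polynomial size and polylogarithmic depth. Sorting, sums and products of polynomially many rationals, and transitive closure are in $\mathrm{NC}^2$.

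For a polynomially bounded positive integer $B$, write
$$\rho=1+1/B,\qquad \ell(z)=\lfloor\log_\rho z\rfloor\quad(z>0).$$
If $z$ has polynomial bit length, then $|\ell(z)|$ is polynomially bounded. We compute it in $\mathrm{NC}^2$ by comparing $z$ with all relevant powers of $\rho$. For large enough $B$, the number $\ell(z)/B$ approximates $\ln z$ to any desired inverse-polynomial additive accuracy.

A *fractional allocation* is a matrix $x\ge0$ with $\sum_i x_{ig}=1$ for every $g$. It is *partial* if these sums are only required to be at most 1. Values and prices extend linearly to its rows $x_i$.

We use one external theorem.

**Matching theorem** ([17]; [5, Theorem 1.1]). *In a bipartite graph with polynomially bounded integer edge weights, one can find a maximum-weight perfect matching, or report that no perfect matching exists, in $\mathrm{RNC}^2$ and also in NC.*

A *matching call* takes a polynomial-size bipartite graph with polynomially bounded integer weights and a designated side. It returns a matching of maximum weight among those covering that side, or reports that there is none. This reduces to the matching theorem: pad the designated side with dummy vertices joined to the other side by edges of weight 0, and shift all weights to make them nonnegative.

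We also use integrality of the bipartite matching polytope. If a fractional matching covers the designated side, then so does an integral matching of at least the same weight.

**Lemma 4 (reassignment).** *Suppose each agent has a value for each of polynomially many objects, and $\sigma$ assigns distinct objects to the agents. One matching call finds an assignment $\pi$ of distinct objects such that:*

1. *each agent $i$ weakly prefers $\pi(i)$ to $\sigma(i)$;*
2. *each agent $i$ weakly prefers $\pi(i)$ to every object left unassigned by $\pi$;*
3. *the envy graph, with an arc $i\to j$ when $i$ strictly prefers $\pi(j)$ to $\pi(i)$, is acyclic.*

*Proof.* Join $i$ to each object $o$ that she weakly prefers to $\sigma(i)$. The weight of this edge is the number of objects she values strictly less than $o$. Let $\pi$ be a maximum-weight matching covering the agents. Property 1 holds by construction. Moving an agent to a better unassigned object, or rotating objects along an envy cycle, uses only edges of the graph and strictly increases the weight. This gives properties 2 and 3. ∎

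## 3. Reduction to envy at most one

Sections 4–6 prove the following proposition. Part (b) is needed only for Theorem 2.

**Proposition 5.** *Let $u\in[0,1]^{n\times m}$ satisfy $\max_g u_{ig}=1$ for every $i$. Four matching calls and $\mathrm{NC}^2$ processing find an allocation $A$ such that:*

*(a) $u_i(A_j)\le u_i(A_i)+1$ for all $i,j$;*

*(b) every partial fractional allocation $y$ satisfies*
$$\sum_i\frac{u_i(y_i)}{1+u_i(A_i)}\le1.01\,n.$$

*Proof of Theorem 1.* Add goods of value zero, if necessary, so that $m>n$. Apply Lemma 4 to the goods, starting from any assignment $\sigma$. Let $h_i$ be the good assigned to $i$, let $H=\{h_1,\dots,h_n\}$, and put
$$\mu_i=\max_{g\notin H}v_{ig}\le v_{ih_i}.$$
For $g\notin H$, set $u_{ig}=v_{ig}/\mu_i$ if $\mu_i>0$, and $u_{ig}=1$ otherwise. In both cases $v_{ig}=\mu_iu_{ig}$.

Proposition 5 gives an allocation $A'$ of $M\setminus H$. Output $A_i=A'_i\cup\{h_i\}$. For all $i,j$,
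$$v_i(A_j\setminus\{h_j\})=\mu_iu_i(A'_j)\le\mu_i\bigl(1+u_i(A'_i)\bigr)\le v_i(A_i).\tag{1}$$
Thus $A$ is EF1. Deleting the added goods preserves EF1, because if $h_j$ is one of them then (1) says that nobody envies $j$. ∎

All five matching instances will have size and weights polynomial in $n$ and $m$ alone. With unit-cost arithmetic and comparisons, the algorithm therefore has depth $\operatorname{polylog}(n+m)$ and work $\operatorname{poly}(n,m)$ for arbitrary real values.

Throughout Sections 4–6, $u$ is as in Proposition 5, and
$$\gamma=\frac1{nm},\qquad \delta=\frac1{100\,n^4m^2},\qquad \eta=n^2\delta.$$
These parameters satisfy
$$(n+1)\eta\le\gamma/m.\tag{2}$$

## 4. An approximate market equilibrium

**Lemma 6.** *One matching call finds a fractional allocation $x$, prices $p_g\ge0$, and numbers $\beta_i>0$ such that, for every agent $i$:*

- **(M1)** $p(x_i)=1$;
- **(M2)** $p_g\le\beta_iu_{ig}\le\beta_i$ *whenever* $x_{ig}>0$;
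- **(M3)** $\beta_iu_i(y)\le p(y)+\delta$ *for every* $y\in[0,1]^m$.

*In particular, the prices sum to $n$, and $\beta_i\ge1/m$.*

*Proof.* Let $B=4(n+m)/\delta$, with $\rho$ and $\ell$ as in Section 2. Call a good $g$ *admissible* for $i$ if $u_{ig}\ge1/(nB)$.

Give each agent $B$ *coins*. Give each good $g$ the *positions* $(g,1),\dots,(g,nB)$. If $g$ is admissible for $i$, join each coin of $i$ to each position $(g,k)$ by an edge of weight $\ell(u_{ig})-\ell(k)$. Find a maximum-weight matching covering the coins. One exists because every agent has an admissible good.

Let $f_{ig}$ be the number of coins of $i$ on $g$, and let $k_g=\sum_if_{ig}$. Since $\ell$ is nondecreasing, it is always optimal to use the first $k_g$ positions of $g$. Hence $f$ maximizes
$$W(f)=\sum_{i,g:\,f_{ig}>0}f_{ig}\,\ell(u_{ig})-\sum_g\sum_{k=1}^{k_g}\ell(k)\tag{3}$$
over all placements of the coins on admissible goods.

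We claim that, if $f_{ig}>0$, then every good $h$ satisfies
$$\frac{u_{ih}}{k_h+1}\le\rho^2\,\frac{u_{ig}}{k_g}.\tag{4}$$
This is trivial for $h=g$. If $h\ne g$ is admissible, moving one coin of $i$ from $g$ to $h$ cannot increase $W$. So
$$\ell(u_{ih})-\ell(k_h+1)\le\ell(u_{ig})-\ell(k_g).$$
Removing the floors changes each side by less than 1, which gives (4).

For the remaining case, choose $h^*$ with $u_{ih^*}=1$. The right side of (4) is at least $1/(nB)$. This is immediate if $h^*=g$. Otherwise it follows from (4) for $h^*$, because $k_{h^*}+1\le nB$. Hence (4) also holds for inadmissible $h$.

Now set
$$p_g=\frac{k_g}B,\qquad x_{ig}=\frac{f_{ig}}{k_g}\quad(k_g>0),\qquad \beta_i=\max_{g:\,f_{ig}>0}\frac{p_g}{u_{ig}}.$$
Give goods with $k_g=0$ entirely to agent 1; their price is zero. Properties (M1) and (M2) are immediate. Summing (M1) over the agents shows that the prices sum to $n$. Also $1=p(x_i)\le m\beta_i$.

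Apply (4) to a good $g$ attaining the maximum in $\beta_i$. This gives $\beta_iu_{ih}\le\rho^2(p_h+1/B)$ for every $h$. Since $\rho^2\le1+3/B\le4$, every $y\in[0,1]^m$ satisfies
$$\beta_iu_i(y)\le\rho^2\Bigl(p(y)+\frac mB\Bigr)\le p(y)+\frac{3n+4m}{B}\le p(y)+\delta.$$
This proves (M3). ∎

## 5. Rounding down with a margin

The usual Shmoys–Tardos rounding changes agent $i$'s spending by at most $\beta_i$. We need a slightly better lower bound.

**Lemma 7.** *Given the output of Lemma 6, one matching call finds an allocation $R$ such that, for every $i$:*

- **(R1)** $x_{ig}>0$ *for all* $g\in R_i$;
- **(R2)** $p(R_i)\ge1-(1-\gamma)\beta_i$;
- **(R3)** *if $R_i\neq\emptyset$, deleting a most expensive good from $R_i$ leaves a bundle of price at most 1.*

*Proof.* Number the goods so that $p_1\ge\dots\ge p_m$. Write $[t]=\{1,\dots,t\}$ and $X_{it}=\sum_{g\le t}x_{ig}$.

Create a *slot* $(i,s)$ for each agent $i$ and each $s\in[m]$. Join good $g$ to slot $(i,s)$ if the intervals $(X_{i,g-1},X_{ig}]$ and $(s-1,s]$ overlap in positive length. The overlap lengths form a fractional matching that covers the goods.

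Call $(i,s)$ *nearly full* if $X_{im}>s-\gamma$. Its *deadline* is then the least $t$ with $X_{it}>s-\gamma$. Give an edge weight 1 if its slot is nearly full and its good comes no later than the deadline. Give all other edges weight 0.

At a nearly full slot with deadline $t$, the edges of weight 1 have total fractional mass
$$\min(X_{it},s)-(s-1)>1-\gamma.$$
Let $K\le nm$ be the number of nearly full slots. The fractional matching has weight greater than $K-1$, since $K\gamma\le1$. By integrality, a maximum-weight matching covering the goods has weight $K$. It therefore matches every nearly full slot to a good no later than its deadline.

Let $R_i$ be the set of goods matched to $i$'s slots. Property (R1) is immediate. We claim that, for $0\le t\le m$,
$$X_{it}-(1-\gamma)\le|R_i\cap[t]|\le X_{it}+1.\tag{5}$$
For the upper bound, goods in $[t]$ are adjacent only to the first $\lceil X_{it}\rceil$ slots of $i$. For the lower bound, every slot $(i,s)$ with $s<X_{it}+\gamma$ is nearly full and has deadline at most $t$. There are $\lceil X_{it}+\gamma\rceil-1$ such slots.

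For $z\ge0$, let $t(z)$ be the number of goods of price greater than $z$. Then
$$1=\int_0^\infty X_{i,t(z)}\,dz,\qquad p(R_i)=\int_0^\infty|R_i\cap[t(z)]|\,dz.$$
By (M2) and (R1), both integrands vanish for $z\ge\beta_i$. Integrating the lower bound in (5) over $[0,\beta_i]$ gives (R2).

Deleting a most expensive good of $R_i$ lowers the second integrand by 1 wherever it is positive. By the upper bound in (5), the result is at most the first integrand. This gives (R3). ∎

Next we trim the bundles to a common budget $\tau$.

**Lemma 8.** *In $\mathrm{NC}^2$ we can find $\tau\in[1,2]$ and bundles $C_i\subseteq R_i$, omitting at most $n$ goods in total, such that the deficits $d_i=\tau-p(C_i)$ satisfy*
$$0\le d_i\le\min(2,\ \beta_i-\eta),\tag{6}$$
$$\beta_i\bigl(u_i(C_j)-u_i(C_i)\bigr)\le d_i-d_j+\delta\quad\text{for all }i,j.\tag{7}$$

*Proof.* Consider the $n+1$ disjoint intervals $(1+k\eta,\,1+(k+1)\eta]$ for $k=0,\dots,n$. One of them contains none of the $n$ numbers $p(R_i)$. Call it $(\tau,\tau+\eta]$. Then $1\le\tau\le1+n\eta\le2$, so all deficits will be at most 2.

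If $p(R_i)\le\tau$, set $C_i=R_i$. Then $d_i\ge0$. By (R2), (2) and $\beta_i\ge1/m$,
$$d_i\le n\eta+(1-\gamma)\beta_i\le\beta_i-\eta.$$

Otherwise $p(R_i)>\tau+\eta$. Obtain $C_i$ by deleting a most expensive good from $R_i$. Property (R3) gives $d_i\ge0$. The deleted good costs at most $\beta_i$, so $d_i<\beta_i-\eta$. This proves (6).

Finally, (M3), (M2) and (R1) give
$$\beta_iu_i(C_j)\le\tau-d_j+\delta,\qquad \beta_iu_i(C_i)\ge\tau-d_i.\tag{8}$$
Subtracting gives (7). ∎

## 6. Completion weighted by deficits

**Lemma 9 (completion).** *Suppose that disjoint bundles $C_1,\dots,C_n$ omit at most $n$ goods, and that numbers $d_i,\beta_i$ satisfy (6) and (7). Two matching calls find an allocation $A$ such that, for all $i,j$,*
$$u_i(A_i)\ge u_i(C_i)\qquad\text{and}\qquad u_i(A_j)\le u_i(A_i)+1.$$

*Proof.* **Eliminating envy cycles.** Apply Lemma 4 to the $n$ objects $C_1,\dots,C_n$, starting from the identity assignment. We obtain a permutation $\pi$ such that the bundles $D_i=C_{\pi(i)}$ have an acyclic envy graph and satisfy $u_i(D_i)\ge u_i(C_i)$.

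By (7), the last inequality implies $d_{\pi(i)}\le d_i+\delta$ for every $i$. Starting at $\pi(j)$, we reach $j$ after at most $n-1$ applications of $\pi$. Hence
$$d_j\le d_{\pi(j)}+(n-1)\delta.$$
Write $e_{ij}=u_i(D_j)-u_i(D_i)$. Using (7) again,
$$\beta_ie_{ij}\le\beta_i\bigl(u_i(C_{\pi(j)})-u_i(C_i)\bigr)\le d_i-d_{\pi(j)}+\delta\le d_i-d_j+n\delta.\tag{9}$$

**Perturbing the deficits.** Let $\kappa_i\in\{0,\dots,n-1\}$ be the number of other agents reachable from $i$ in the envy graph. By acyclicity, $e_{ij}>0$ implies $\kappa_i\ge\kappa_j+1$. Define
$$\lambda_i=d_i+(n+1)\delta\,\kappa_i.$$
By (6), we have $0\le\lambda_i\le d_i+n^2\delta\le\beta_i$. If $e_{ij}>0$, then $\lambda_i>0$, and (9) gives
$$\lambda_ie_{ij}\le\beta_ie_{ij}\le\lambda_i-\lambda_j-\delta.\tag{10}$$

**Matching the leftover goods.** Pad the omitted goods to exactly $n$ with dummy goods of value zero. Find a maximum-weight perfect matching between the agents and these goods, with weights
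$$w(i,g)=\lfloor\lambda_iu_{ig}/\delta\rfloor.$$
These are integers between $0$ and $2/\delta+n^2$. Let $g_i$ be the good matched to $i$, and set $A_i=D_i\cup\{g_i\}$, discarding dummies. Clearly $u_i(A_i)\ge u_i(C_i)$.

Fix $i\neq j$. The final envy of $i$ for $j$ is
$$u_i(A_j)-u_i(A_i)=e_{ij}+u_{ig_j}-u_{ig_i}.$$
If $e_{ij}\le0$, this is at most 1.

Suppose $e_{ij}>0$. Swapping $g_i$ and $g_j$ does not improve the matching, so
$$w(i,g_j)-w(i,g_i)\le w(j,g_j)-w(j,g_i)\le\lambda_j/\delta.$$
Removing the floors on the left gives
$$\lambda_i(u_{ig_j}-u_{ig_i})\le\lambda_j+\delta.\tag{11}$$
Adding (10) and (11) yields $\lambda_i\bigl(u_i(A_j)-u_i(A_i)\bigr)\le\lambda_i$. Divide by $\lambda_i>0$. ∎

*Proof of Proposition 5.* Apply Lemmas 6–9 in order. They use four matching calls. All other steps are sorting, rational arithmetic and one transitive closure. Lemma 9 gives (a).

By (8) and (6),
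$$\beta_i\bigl(1+u_i(A_i)\bigr)\ge\beta_i+\tau-d_i\ge1.$$
For any partial fractional allocation $y$, property (M3) therefore gives
$$\sum_i\frac{u_i(y_i)}{1+u_i(A_i)}\le\sum_i\beta_iu_i(y_i)\le\sum_i\bigl(p(y_i)+\delta\bigr)\le(1+\delta)n.$$
This proves (b). ∎

The proof of Theorem 1 is now complete.

## 7. Nash welfare

The proof of Theorem 1 allows any initial assignment $\sigma$. We choose it by rounding the spending-restricted convex program of Cole et al. [6], which builds on [7]. Related roundings for Nash welfare appear in [9, 12]. As before, assume $m>n$.

**Lemma 10.** *If $\mathrm{OPT}>0$, one matching call finds a partial fractional allocation $x$ and numbers $q_g\in[0,1]$ with the following properties. If $x_{ig}>0$, then $v_{ig}>0$ and $q_g>0$. Every agent satisfies $\sum_gx_{ig}q_g=1$. Finally,*
$$\Phi:=\sum_{i,g:\,x_{ig}>0}x_{ig}q_g\ln\frac{v_{ig}}{q_g}\ \ge\ n\ln\mathrm{OPT}-0.01n.$$

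*Proof.* Use coins and positions as in Lemma 6, now with $B=10^4m^2$ and only $B$ positions per good. Whenever $v_{ig}>0$, join each coin of $i$ to each position $(g,k)$ with weight $\ell(v_{ig})-\ell(k)$.

For a placement $f$ with column sums $k_g\le B$, put $q_g=k_g/B$ and $x_{ig}=f_{ig}/k_g$, with $x_{ig}=0$ if $k_g=0$. The first two properties hold, and
$$\Phi(f)=\frac1B\sum_{i,g:\,f_{ig}>0}f_{ig}\ln\frac{Bv_{ig}}{k_g}.$$

We first exhibit a good placement. Let $O$ maximize Nash welfare. The integers
$$\bigl\lfloor(B+m)v_{ig}/v_i(O_i)\bigr\rfloor,\qquad g\in O_i,$$
sum to at least $B$. So agent $i$ can place her $B$ coins on $O_i$ without exceeding these numbers. This gives a feasible placement $f^*$ with
$$\Phi(f^*)\ge\sum_i\ln\frac{B\,v_i(O_i)}{B+m}\ge n\ln\mathrm{OPT}-\frac{nm}B.$$

The matching call returns a placement $f$ maximizing the function $W$ in (3), with $v$ in place of $u$. For every placement, $W\ln\rho$ differs from $\sum f_{ig}\ln v_{ig}-\sum_g\ln(k_g!)$ by at most $nB\ln\rho\le n$. Moreover, with the convention $0\ln0=0$,
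$$0\le\ln(k!)-(k\ln k-k)\le1+\ln B\qquad(0\le k\le B).$$
Since $\sum_gk_g=nB$ for every placement, $W(f)\ge W(f^*)$ implies
$$B\Phi(f)\ge B\Phi(f^*)-2n-m(1+\ln B).$$
The total loss relative to $n\ln\mathrm{OPT}$ is at most $nm(4+\ln B)/B\le0.01n$. ∎

*Proof of Theorem 2.* Make the matching call of Lemma 10. If it fails, then $\mathrm{OPT}=0$ and Theorem 1 suffices. If it succeeds, then $f/B$ is a fractional matching of all agents to positively valued goods, so $\mathrm{OPT}>0$ and the lemma applies.

**Choosing $\sigma$.** Each row $x_i$ has total mass at least 1, since $q_g\le1$. Write $x_i=z_i+y_i$, where $z_i$ is the one unit of mass in $x_i$ that agent $i$ values most. Then $z$ is a fractional matching covering the agents. Agent $i$ weakly prefers every good in the support of $z_i$ to every good in the support of $y_i$.

Let $r_i=v_i(y_i)$. Set $t_i=2r_i$ if $r_i>0$. Otherwise let $t_i$ be the smallest positive value $v_{ig}$ of agent $i$. For $a>0$, define
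$$\psi(a)=\max_{0<q\le1}q\Bigl(1+\ln\frac aq\Bigr)=\begin{cases}a,&a\le1,\\ 1+\ln a,&a\ge1.\end{cases}$$
This function is increasing and satisfies $\psi(a)\le a$.

Give each edge $(i,g)$ in the support of $z$ an integer weight within 1 of $200\,\psi(v_{ig}/t_i)$. These weights are polynomially bounded. Let $\sigma$ be a maximum-weight matching covering the agents. By integrality,
$$\sum_i\psi(v_{i\sigma(i)}/t_i)\ge\sum_{i,g:\,z_{ig}>0}z_{ig}\,\psi(v_{ig}/t_i)-0.01n.\tag{12}$$

Run the algorithm of Theorem 1 from this $\sigma$. Let $A$ be the resulting EF1 allocation and put $F_i=v_i(A_i)$. Property 1 of Lemma 4 gives $F_i\ge v_{i\sigma(i)}>0$.

**Bounding the $r_i$.** We claim that
$$\sum_i r_i/F_i\le2.01\,n.\tag{13}$$
The left side equals $\sum_{i,g}y_{ig}v_{ig}/F_i$. Whenever $y_{ig}>0$, we have $v_{ig}\le v_{i\sigma(i)}\le F_i$. So the $n$ reserved goods in $H$ contribute at most $n$. By the last inequality in (1) and Proposition 5(b), the other goods contribute at most $1.01n$.

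**Comparing with $\Phi$.** The definition of $\psi$ gives, whenever $x_{ig}>0$,
$$q_g\ln(v_{ig}/q_g)\le q_g(\ln t_i-1)+\psi(v_{ig}/t_i).$$
Multiply by $x_{ig}$ and sum. The $\psi$-terms belonging to $y_i$ contribute at most $r_i/t_i\le1/2$. Those belonging to $z$ are bounded by (12). With $s_i=t_i/F_i$, we obtain
$$\Phi-\sum_i\ln F_i\le0.51n+\sum_i\bigl[\ln s_i-1+\psi(1/s_i)\bigr].\tag{14}$$

If $s_i\le1$, the bracket is zero. If $s_i>1$, then $r_i>0$ by the choice of $t_i$, and the bracket equals
$$\ln s_i-1+\frac1{s_i}\le\frac{s_i}6=\frac{r_i}{3F_i}.$$
To check the inequality, consider $s/6-\ln s+1-1/s$. Its derivative is $(s^2-6s+6)/(6s^2)$, so its minimum on $[1,\infty)$ is attained at $1$ or at $3+\sqrt3$. Its values there are $1/6$ and more than $0.02$.

Combining Lemma 10, (13) and (14),
$$\ln\mathrm{OPT}-\frac1n\sum_i\ln F_i\le0.01+0.51+0.67=1.19.$$
Since $e^{-1.19}>0.3$, the theorem follows. ∎

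## 8. Subadditive valuations

Here each $v_i$ is a nonnegative monotone set function with $v_i(S\cup T)\le v_i(S)+v_i(T)$.

*Proof of Theorem 3.* If $m\le n$, give the goods to distinct agents. Otherwise we maintain a partition of $M$ into $n+k$ nonempty *blocks*, with $k\ge1$, and an assignment $\pi$ of distinct blocks to the agents. The assignment satisfies properties 2 and 3 of Lemma 4, as well as the invariant
$$v_i(P)\le2v_i(\pi(i))\quad\text{for every agent $i$ and every block $P$ with $|P|\ge2$.}\tag{15}$$

Start with singleton blocks and apply Lemma 4. While $k\ge2$, do the following.

1. Merge the $k$ unassigned blocks in pairs, leaving one alone if $k$ is odd. By property 2 and subadditivity, each merged block satisfies (15).
2. Query all agents' values for the new blocks, and apply Lemma 4 starting from $\pi$. No agent's value decreases, so (15) is preserved.

Each round replaces $k$ by $\lceil k/2\rceil$. After $O(\log m)$ rounds, exactly one unassigned block $U$ remains.

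The envy graph is acyclic, so some agent $j$ is envied by nobody. Add $U$ to her block. Every agent $i$ satisfies
$$v_i(\pi(j)\cup U)\le v_i(\pi(j))+v_i(U)\le2v_i(\pi(i)).$$
In the final allocation $A$, every bundle with at least two goods is therefore worth at most $2v_i(A_i)$ to each agent $i$. Removing the good from a singleton bundle leaves it empty. By monotonicity, $A$ is ½-EFX. ∎

## 9. Open problems

The work of our EF1 algorithm is a large polynomial, which we have not tried to optimize. Can EF1 be computed with near-linear work and polylogarithmic depth? Our market step also relies on additive values for goods. We do not know whether exact EF1 is in NC for chores or for general monotone valuations.
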